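\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\dive}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\eps}{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Wet--Dry Fronts with Bottom Friction]{On the Existence and Stability of Wet--Dry Fronts for the Saint-Venant Equations with Bottom Friction}
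\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the free boundary problem for the two-dimensional Saint-Venant equations with friction $-|u|u/h^\beta$, $\beta\ge1$, which includes the laws of Ch\'ezy and Manning. At a front advancing over a dry bed, the depth vanishes like the power $1/(1+\beta)$ of the distance, and the velocity is in general not Lipschitz. We prove local existence and uniqueness for compatible data of any size, with a smooth front of any shape, over any smooth bed. For $\beta=1$ we need one explicit inequality, which always holds for one-dimensional flows. We then prove that the flood wave running down a dry incline is nonlinearly exponentially stable under transversally periodic, exponentially localized perturbations, for every $\beta\ge 1$ and every Froude number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

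A shallow layer of water spreading over a rough dry bed is governed by the following free boundary problem for the Saint-Venant equations:
\begin{equation}\label{SV}
\begin{cases}
h_t+\dive(hu)=0&\text{in }\Omega(t),\\
u_t+u\cdot\nabla u+g\nabla h+\nabla b=-h^{-\beta}F(u)&\text{in }\Omega(t),\\
h>0\ \text{ in }\Omega(t),\qquad h=0&\text{on }\partial\Omega(t),\\
\mathcal V(\partial\Omega(t))=u\cdot n&\text{on }\partial\Omega(t),\\
(h,u)|_{t=0}=(h_0,u_0)&\text{in }\Omega(0).
\end{cases}
\end{equation}
The Eulerian variable $X$ ranges over $\RR^2$ or $\RR\times\TT$, where $\TT$ is a circle of any length. The unknowns are the depth $h$, the velocity $u\in\RR^2$ and the wet region $\Omega(t)$. The front $\partial\Omega(t)$ has outer unit normal $n$ and normal velocity $\mathcal V$. The constant $g>0$ measures gravity, and the smooth function $b(X)/g$ is the elevation of the bed. The friction law is
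\begin{equation}\label{friction}
F(u)=|u|u,\qquad \beta\ge1,\qquad\text{and we put}\quad \alpha:=\frac1{1+\beta}\le\frac12 .
\end{equation}
The drag coefficient has been scaled to one. Ch\'ezy's law is $\beta=1$ and Manning's law is $\beta=\frac43$.

The friction term is unbounded at a moving front, and there it must be balanced by the pressure:
\begin{equation}\label{tip}
g\alpha\nabla h^{1+\beta}=-|u|u\quad\text{on }\partial\Omega(t),\qquad\text{so that}\quad h\sim\operatorname{dist}(X,\partial\Omega(t))^{\alpha}.
\end{equation}
The basic example is the flood wave on the incline $b=-X_1$:
\begin{equation}\label{wave}
h=H(X_1-t),\quad u=e_1,\qquad gH'=1-H^{-\beta},\quad H(-\infty)=1,\quad H(0)=0 .
\end{equation}
Its Froude number is $\mathrm{Fr}=g^{-1/2}$. Our purpose is to construct solutions of \eqref{SV} with the behavior \eqref{tip}, and to prove that \eqref{wave} is stable.

The tip region \eqref{tip} has been studied by formal methods since the 1950s. Dressler \cite{Dressler} computed the effect of Ch\'ezy friction on the dam-break wave and found that his expansion fails near the front. Whitham \cite{Whitham} treated the tip as a boundary layer in which friction balances pressure, and Hogg--Pritchard \cite{HP} developed the asymptotics further. To our knowledge, no existence or uniqueness theorem for such fronts has been proved, even in one space dimension.

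Without friction and topography, \eqref{SV} is the isentropic Euler system with adiabatic exponent $2$. The natural boundary behavior is then the physical vacuum $h\sim\operatorname{dist}$. Its local theory is due to Coutand--Shkoller \cite{CS} and Jang--Masmoudi \cite{JM}; see also Ifrim--Tataru \cite{IT}. Lannes--M\'etivier \cite{LM} solved the one-dimensional shoreline problem with topography. Luo--Zeng \cite{LZ} obtained global solutions with linear damping, and Li--Wang--Xin \cite{LWX} treated the viscous Saint-Venant system. None of these results allows the singular friction in \eqref{SV}, which changes the order of vanishing of $h$.

For traveling waves that join two \emph{positive} depths $H_L>H_R$, with $\beta=1$, much is known. Yang--Zumbrun \cite{YZ} and Sukhtayev--Yang--Zumbrun \cite{SYZ} proved one-dimensional stability for $\mathrm{Fr}<2$. Faye--Rodrigues--Yang--Zumbrun \cite{FRYZ} obtained stability in exponentially weighted norms up to a larger threshold that depends on $H_L/H_R$. Yang--Zumbrun \cite{YZ2} studied two-dimensional spectral stability, partly numerically. The wave \eqref{wave} is the degenerate case $H_R=0$. For this wave, the closest work we know is the one-dimensional linear analysis of Langham--Hogg \cite{LH}.

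\subsection{Reformulation on a Fixed Domain}
We describe the flow relative to one of two reference configurations.
\begin{itemize}
\item[(B)] $\Omega$ is a bounded smooth domain, $\bar h(x)>0$ is a reference depth, $\mathbf c=0$ and $\lambda=0$.
\item[(W)] $\Omega=(-\infty,0)\times\TT$, $b=-X_1$, $\bar h=H(x_1)$, $\mathbf c=e_1$ and $\lambda=\beta/g$.
\end{itemize}
Let $z$ be the distance to $\partial\Omega$ and $y$ the arclength coordinate of the nearest boundary point. Fix a small $z_0>0$. Let $d\le1$ be a smooth nondecreasing function of $z$, equal to $z$ for $z\le3z_0$ and constant for $z\ge4z_0$. With the space $\cB_\infty$ defined in \S\ref{notation}, we assume
\begin{equation}\label{ref}
\bar h^{1+\beta}/d\in\cB_\infty,\qquad \inf_\Omega\,\bar h^{1+\beta}/d>0 .
\end{equation}
In (W) this follows from $g\alpha\,\partial_zH^{1+\beta}=1-H^\beta$. We take $z_0$ so small that $\partial_z\bar h>0$ for $z\le z_0$.

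Let $0\le\chi(z)\le1$ be a cut-off function, equal to $1$ for $z\le z_0/2$ and to $0$ for $z\ge z_0$, and put $\nu=-\chi\nabla z$. A \emph{state} is a pair $U=(\psi,v)$, consisting of a function and a vector field of $(t,x)$, $x\in\Omega$. It describes the flow in $\Omega(t)=\Phi(t,\Omega)$ given by
\begin{equation}\label{param}
\Phi=x+t\mathbf c+\psi\nu,\qquad h\circ\Phi=\bar h\,e^{(1-\chi)\psi},\qquad u\circ\Phi=\Phi_t+Kv,
\end{equation}
where $K$ is the Jacobian matrix of $\Phi$. Near the front this is a hodograph transformation, of the kind used in \cite{DH} for the porous medium equation.

From now on, Eulerian functions are composed with $\Phi$ without change of name. The symbols $\nabla$ and $\dive$ refer to $x$, and $\nabla_X=K^{-\top}\nabla$. We write $J=\det K$, and $D=\partial_t+v\cdot\nabla$ is the material derivative. The kinematic condition says that $v$ is tangent to $\partial\Omega$. The equations become $P(U)=(P_1,P_2)=0$, where
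\begin{equation}\label{P}
\begin{aligned}
P_1&=\bar h^{-1}\big(\partial_t(Jh)+\dive(Jhv)\big),\\
P_2&=h^\beta(Du+\nabla_Xb)+g\alpha\nabla_Xh^{1+\beta}+F(u).
\end{aligned}
\end{equation}

\subsection{Notations and Conventions}\label{notation}
\begin{itemize}
\item $I$ is $[0,T]$ or $[0,\infty)$. A function is \emph{flat} if it vanishes to infinite order at $t=0$. We fix a smooth $\zeta(t)$, equal to $1$ for $t\le1$ and to $0$ for $t\ge2$.
\item For a vector field $v$ we put $v^z=v\cdot\nabla d$. Near $\partial\Omega$ we write $v=v^z\partial_z+v^y\partial_y$ and $\mathrm dx=\jmath\dd z\dd y$, so that $\jmath\dive v=\partial_z(\jmath v^z)+\partial_y(\jmath v^y)$.
\item $Z^\gamma$ is a product of $|\gamma|$ of the fields
\[
Z_0=\partial_t,\quad Z_1=\chi z\partial_z,\quad Z_2=\chi\partial_y,\quad Z_3=(1-\chi)\partial_{x_1},\quad Z_4=(1-\chi)\partial_{x_2}.
\]
\item For a weight $\omega$, $|f|_\omega^2=\int_\Omega\omega|f|^2\dd x$.
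\item Let $\sigma>0$; its value matters only if $I=[0,\infty)$. The space $\cA$ consists of the functions for which
\[
\|f\|_k^2=\sum_{|\gamma|\le k}\ \sup_{j\ge0}\int_I\int_{\{2^{-j-1}<d\le2^{-j}\}}e^{2\sigma t-\lambda x_1}|Z^\gamma f|^2\,\frac{\mathrm dx}{d}\dd t
\]
is finite for all $k$. We define
\begin{gather*}
\cA^\theta=d^\theta\cA,\qquad \cB=\{f\in\cA:\ \nabla f\in\cA^{-\alpha}\},\\
\cU=\{(\psi,v):\ \psi,\nabla\psi,v\in\cB,\ v^z\in\cA^1\},\qquad \cG=\cA\times\cB^2 .
\end{gather*}
The natural norms of these spaces are also denoted by $\|\cdot\|_k$. For functions of $x$ alone, the integration in $t$ is omitted.
\item $\cA_\infty$ consists of the functions with all $Z^\gamma f$ bounded, and $\cB_\infty=\{f\in\cA_\infty: d^\alpha\nabla f\in\cA_\infty\}$.
\end{itemize}
Thus an element of $\cB$ is a smooth function plus a term of order $d^{1-\alpha}$.

\subsection{Main Results}
Put $m=1-\chi-\nu\cdot\nabla_X\log h$. Let $\Omega_*=\{z\le2z_0\}$ in (B), and $\Omega_*=\Omega$ in (W).

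\begin{Definition}
A state is \emph{admissible} if, for some $c>0$:
\begin{itemize}
\item[(A1)] $\Phi(t,\cdot)$ is an embedding of $\overline\Omega$, $J\ge c$ and $d\,m\ge c$ in $\Omega$, and $|u|\ge c$ in $\Omega_*$;
\item[(A2)] $w\cdot\big(F'(u)+h^\beta\nabla_Xu\big)w\ge c|w|^2$ for all $w\in\RR^2$, in a neighborhood of $\partial\Omega$.
\end{itemize}
A \emph{regular solution} of \eqref{SV} is a solution, $C^1$ in the wet region, which is given by an admissible state that satisfies the bounds defining $\cU$ on $I\times\Omega_*$.
\end{Definition}

In (B) we ask only for $C^1$ regularity away from the front, because $u$ may have zeros there, and $F$ is not smooth at $0$.

We consider data that are smooth in $\Omega(0)$, with $(\Omega(0),h_0)$ described by a function $\psi_0$ as in \eqref{param}. The mass equation reads $hm\psi_t=\mathbf c\cdot\nabla_Xh-\dive_X(hu)$. Hence, under (A1), the equations determine all the derivatives $U_j=\partial_t^jU|_{t=0}$, $j\ge0$, in $\Omega_*$.

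\begin{Definition}
The data are \emph{compatible} if (A1) holds at $t=0$ and every $U_j$ satisfies the bounds defining $\cU$ on $\Omega_*$.
\end{Definition}

Compatibility is clearly necessary for the existence of a regular solution. Our first result shows that it is sufficient when $\beta>1$.

\begin{Theorem}\label{local}
Let $g>0$ and $\beta\ge1$, and let the data be compatible, in either configuration. If $\beta=1$, assume also that
\begin{equation}\label{chezy}
\big|\partial_\tau\big(b-\tfrac12|u_0|^2\big)\big|<2\sqrt2\,g\qquad\text{on }\partial\Omega(0),
\end{equation}
where $\partial_\tau$ is the derivative with respect to arclength. Then there is $T>0$ such that \eqref{SV} has exactly one regular solution on $[0,T]$. Its front is $C^\infty$ in space and time, and \eqref{tip} holds.
\end{Theorem}

The second result is global in time and has no restriction on the parameters.

\begin{Theorem}\label{global}
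Consider configuration {\rm(W)}, with any $g>0$, any $\beta\ge1$ and any transverse period. There are $\sigma,\eps_0,C>0$ and an integer $N$ with the following property. If compatible data satisfy
\begin{equation}\label{small}
\eps:=\sum_{j\le N}\|U_j\|_N\le\eps_0,\qquad \int_{\RR\times\TT}(h_0-H)\dd X=0,
\end{equation}
with $h_0$ and $H$ extended by zero, then \eqref{SV} has a unique global regular solution. It belongs to $\cU$ on $I=[0,\infty)$, and
\begin{equation}\label{decay}
|\psi|+|\nabla\psi|+|u-e_1|\le C\eps\,e^{-\sigma t+\lambda x_1/2}.
\end{equation}
In particular, the front $X_1=t+\psi(t,0,X_2)$ approaches the line $X_1=t$ exponentially in every $C^k$ norm.
\end{Theorem}

\begin{Remark}[The data]
In (B), if $h_0$ satisfies \eqref{ref}, one may take $\Omega=\Omega(0)$, $\bar h=h_0$ and $\psi_0=0$. Lemma \ref{data} constructs compatible data for every smooth front and every positive front speed.

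Theorem \ref{global} applies, for example, to perturbations $(h_0-H,u_0-e_1)$ of zero mass that are supported in $\{X_1\le-z_0\}$, have all derivatives in $L^2(e^{-\lambda X_1}\mathrm dX)$, and are small in finitely many of these norms. The mass condition in \eqref{small} is the usual way of selecting the translate of the wave.
\end{Remark}

\begin{Remark}[Scope]
Condition \eqref{chezy} holds for all one-dimensional flows, for radial flows, and near the flood wave. We do not know whether it is necessary. The theorems concern advancing fronts and compatible data, so they do not cover the initial discontinuity of a dam break.

For $\beta=1$ and $\mathrm{Fr}>2$, the uniform flow behind the wave is unstable in unweighted norms. Theorem \ref{global} is therefore a statement of convective stability, in the sense of \cite{Sattinger,FRYZ}.
\end{Remark}

\begin{Remark}[The method]
The tangential velocity contains the term $-h^\beta|u|^{-1}\partial_\tau(b-\frac12|u|^2)$, which is of order $d^{1-\alpha}$; see Lemma \ref{A2}. The Lagrangian flow map is thus not Lipschitz in general, and this is why we use \eqref{param} and the space $\cB$.

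After linearization, the derivative of the friction with respect to $h$ is as singular as the pressure term. The two combine into a single weighted gradient. For the flood wave this happens exactly, at every Froude number, and one obtains a damped symmetric system.

We use Alinhac's good unknown \cite{Alinhac} and the Nash--Moser theorem, as Lindblad \cite{Lindblad} did for liquids. Regularity at the front is recovered by integrating from the boundary, where a flux vanishes, so as to trade tangential derivatives for better weights. This device is used for viscous gases in \cite[\S2.3]{WZZ}.
\end{Remark}

In \S\ref{sec2} we linearize \eqref{P} and solve a regularized linear system. In \S\ref{sec3} we prove uniform estimates, decay, and regularity at the front. Both theorems are proved in \S\ref{sec4}. Appendix \ref{appA} contains the auxiliary lemmas, and Appendix \ref{appB} treats the initial data.

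\section{Linearization and Regularized Solutions}\label{sec2}

In configuration (B), until Step 3 of \S\ref{pflocal}, we modify $F$ in the disc $\{|u|<c/2\}$, with $c$ as in (A1), so that it becomes smooth. By Lemma \ref{calculus}, the admissible states form an open subset of $\cU$, on which $P$ is a smooth tame map into $\cG$. Indeed, $K$, $u$ and $\nabla_Xh^{1+\beta}$ lie in $\cB_\infty$, and $h^\beta\in d^{1-\alpha}\cA_\infty$. Moreover, $v\cdot\nabla=\sum_{i\ge1}v^iZ_i$ with $v^i\in\cA$, and $\dive v\in\cA$. In (W) one also uses $P(0)=0$.

\subsection{Linearization}
We fix a state $U_*$ in one of two cases:
\begin{itemize}
\item $I=[0,T]$, and $U_*\in\cU$ is admissible, in either configuration;
\item $I=[0,\infty)$, the configuration is (W), $U_*=0$, and $\sigma$ is given by Lemma \ref{frozen}.
\end{itemize}
Let $\cU_0\subset\cU$ and $\cG_0\subset\cG$ be the subspaces of flat elements. If $I=[0,\infty)$, we also require of $q=(q_1,q_2)\in\cG_0$ that
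\begin{equation}\label{masszero}
\int_0^\infty\!\!\int_\Omega\bar hq_1\dd x\dd t=0 .
\end{equation}
Since $\bar hP_1$ is in conservation form, $P(U+W)-P(U)\in\cG_0$ for $W\in\cU_0$. The goal of \S\S\ref{sec2}--\ref{sec3} is the following statement.

\begin{Proposition}\label{linear}
There is an integer $k_0$ such that, for all $U$ in a neighborhood of $U_*$, the map $P'(U):\cU_0\to\cG_0$ is bijective, and $\dot U=P'(U)^{-1}q$ satisfies
\begin{equation}\label{tame}
\|\dot U\|_k\le C_k\big(\|q\|_{k+k_0}+\|U\|_{k+k_0}\|q\|_{k_0}\big)\qquad\text{for all }k\ge0 .
\end{equation}
If $q=0$ for $t\le t_1$, then $\dot U=0$ for $t\le t_1$.
\end{Proposition}

A quantity indexed by $k$ is called \emph{tamely bounded} if it obeys a bound of the form \eqref{tame}. The integer $k_0$ may increase finitely many times, independently of $k$.

Let $\ell=1$ in (B), and $\ell=|H'|/\big((1-\chi)H+\chi|H'|\big)$ in (W). Then $\ell=1$ near $\partial\Omega$, $\ell$ is comparable to $e^{\lambda x_1}$, and $\nabla\log\ell\in\cA_\infty$. For a variation $\dot U=(\dot\psi,\dot v)$, put
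\begin{equation}\label{good}
\xi=\dot\psi K^{-1}\nu,\qquad s=\dot\psi/\ell,\qquad p=Jh(\dot v+D\xi-\xi\cdot\nabla v).
\end{equation}
By \eqref{param} and $u=D\Phi$, the Eulerian variations of the depth and the velocity are
\[
h':=\dot h-\xi\cdot\nabla h=hm\ell s,\qquad u':=\dot u-\xi\cdot\nabla u=\frac{Kp}{Jh}.
\]
We linearize in Eulerian variables and pull back with the Piola identity. The equation $P'(U)\dot U=q$ becomes
\begin{gather*}
\partial_t(Jh')+\dive(Jh'v+p+\bar hP_1\xi)=\bar hq_1,\\
h^\beta(Du'+u'\cdot\nabla_Xu)+F'(u)u'+g\nabla_X(h^\beta h')+\beta h^{\beta-1}h'(Du+\nabla_Xb)+\xi\cdot\nabla P_2=q_2 .
\end{gather*}
The function $\kappa=h^{1+\beta}m$ belongs to $\cB_\infty$ and has a positive lower bound. Introduce the weights
\[
\omega_1=d^{\alpha-1}\ell,\qquad\omega_2=d^{1-2\alpha}/\ell,\qquad\omega_3=d^{-\alpha}/\ell,\qquad\omega_4=d^{-1-\alpha}/\ell .
\]
Multiplying the second equation by $K^\top/(g\kappa\ell)$, we obtain the equivalent system
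\begin{equation}\label{L}
\begin{cases}
\omega_1(AD_1s+Qs)+\dive p=\omega_1f_1,\\
\omega_2GDp+\omega_3Mp+\nabla s+d^{-\alpha}Bs=\omega_3f_2 .
\end{cases}
\end{equation}
Here $D_1=\partial_t+v_1\cdot\nabla$ and, with $a=d^\alpha/(g\kappa Jh)$,
\begin{align*}
A&=d^{1-\alpha}Jhm,\qquad v_1=v+\frac{\bar hP_1}{Jhm}K^{-1}\nu,\qquad \omega_1Q=\partial_t(\omega_1A)+\dive(\omega_1Av_1),\\
G&=a\,d^{\alpha-1}h^\beta K^\top K,\qquad M=aK^\top\big(F'(u)+h^\beta\nabla_Xu\big)K+aJh^{1+\beta}K^\top D\Big(\frac K{Jh}\Big),\\
B&=d^\alpha\nabla\log(\kappa\ell)+\frac{d^\alpha}{g\kappa}K^\top\big(\beta h^\beta m(Du+\nabla_Xb)+\nu\cdot\nabla_XP_2\big),\\
f_1&=\bar hq_1/\omega_1,\qquad f_2=d^\alpha K^\top q_2/(g\kappa).
\end{align*}
Put $\Lambda_k=1+\|U\|_{k+k_0}$ and $\delta(t)=Ce^{-\sigma t}$. For $U$ near $U_*$, the quantity $\Lambda_2$ is bounded and the following properties hold.
\begin{itemize}
\item[(C1)] The coefficients $A,Q,G,M,B,v^i,v_1^i$ lie in $\cA_\infty$, and their $Z$-derivatives of order $k$ are bounded by $C_k\Lambda_k$. Moreover, $A\ge c$ and $G=G^\top\ge c$.
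\item[(C2)] The functions $\partial_tA,\partial_tG,Q,B,v^i,v_1^i$ and their first $Z$-derivatives are bounded by $\delta(t)$. As quadratic forms, $\omega_3M\ge c\,\omega_3-\delta\omega_2$.
\item[(C3)] Let $I=[0,\infty)$. At $U=0$ we have $v=v_1=0$, $Q=0$ and $B=0$, and the remaining coefficients $A_0,G_0,M_0$ are independent of $t$ and uniformly positive. For general $U$, each coefficient differs from its value at $U=0$ by an element of $\cA$ whose $k$-th norm is at most $C_k\|U\|_{k+k_0}$.
\end{itemize}
Property (C1) follows from the formulas, since $\nabla u,\nabla\kappa,\nabla P_2\in d^{-\alpha}\cA_\infty$ and $h^\beta\nabla_Xu\in d^{1-2\alpha}\cA_\infty\subset\cA_\infty$. On a bounded interval, (C2) follows from (A2): the last term of $M$ is $O(d^{1-\alpha})$, and $\omega_3\le C\omega_2$ away from $\partial\Omega$.

For (C3), note that $F'(e_1)=\operatorname{diag}(2,1)$. At $U=0$ we have $\kappa\ell=H^\beta|H'|=(1-H^\beta)/g$, so \eqref{wave} gives the cancellation
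\[
d^{-\alpha}B=\nabla\log(1-H^\beta)-\frac{\beta}{gH}e_1=0 .
\]
The rest of (C3) follows from Lemma \ref{calculus}. It implies (C2) on $[0,\infty)$ for small $U$.

\subsection{The Regularized Problem}
Let $\cX$ be the class of flat pairs $(s,p)$, smooth in $I\times\Omega$, for which all the norms
\[
|Z^\gamma s|_{\omega_1},\qquad|Z^\gamma p|_{\omega_3},\qquad|Z^\gamma p^z|_{\omega_4}
\]
are square integrable on bounded time intervals. The last condition says that no mass crosses the front. Indeed, $\omega_1\omega_4=d^{-2}$, so cutting off near $\partial\Omega$ and at infinity gives
\begin{equation}\label{ibp}
\int_\Omega\dive(\phi p)\dd x=0\qquad\text{if }|\phi|_{\omega_1}<\infty\text{ and }\dive(\phi p)\in L^1 .
\end{equation}
Likewise, integration by parts along a field $Z_i$, $i\geq1$, produces no boundary term.

If $\dot U\in\cU_0$, then \eqref{good} gives $\ell s,p\in\cA$ and $p^z\in\cA^\alpha$. Hence $(s,p)\in\cX$.

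\begin{Lemma}\label{reg}
Let $q\in\cG_0$ and $0<\epsilon\le1$. System \eqref{L}, with $\omega_2$ replaced by $\omega_2^\epsilon=\omega_2+\epsilon\omega_4$, has a solution in $\cX$ for which all $|Z^\gamma p|_{\omega_4}$ are locally bounded in time.
\end{Lemma}

\begin{proof}
Take $(d\,\omega_1)^{1/2}s$ and $(d\,\omega_2^\epsilon)^{1/2}p$ as unknowns. In the resulting system, both $\dive$ and $\nabla$ are multiplied by $(\omega_1\omega_2^\epsilon)^{-1/2}\in d\cA_\infty$. The system is therefore symmetric hyperbolic in the fields $Z_i$, with coefficients in $\cA_\infty$.

With $\log z$ as normal coordinate, $\Omega$ is a complete manifold with cylindrical ends, and the coefficients are bounded together with all their derivatives. The sources and all their derivatives lie in $L^2(\mathrm dx/d)$. The classical theory gives a solution in every Sobolev space with zero initial data. It is flat because the sources are flat.
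\end{proof}

\section{Uniform Estimates for the Linearized Problem}\label{sec3}

For $0\le\epsilon\le1$, put
\[
Y_k=\sum_{|\gamma|\le k}\big(|Z^\gamma s|_{\omega_1}+|Z^\gamma p|_{\omega_3+\omega_2^\epsilon}\big),\qquad
S_k=\sum_{|\gamma|\le k}\big(|Z^\gamma f_1|_{\omega_1}+|Z^\gamma f_2|_{\omega_3}\big).
\]
Summing over the dyadic shells in the definition of $\cA$ gives
\begin{equation}\label{Sk}
\|e^{\sigma t}S_k\|_{L^2(I)}\le C_k\sum_{i\le k}\Lambda_{k-i}\|q\|_i .
\end{equation}

\subsection{Energy Estimates}

\begin{Lemma}\label{energy}
For $q\in\cG_0$, system \eqref{L} has exactly one solution in $\cX$. It vanishes for $t\le t_1$ if $q$ does. The norms $\|e^{-\sigma t/2}Y_k\|_{L^2(I)}$ are tamely bounded, and
\begin{equation}\label{flux}
\sum_{|\gamma|\le k}|Z^\gamma p^z|_{\omega_4}\le C_k\Big(S_k+\sum_{i\le k+1}\Lambda_{k+1-i}Y_i\Big).
\end{equation}
\end{Lemma}

\begin{proof}
Steps 1--4 apply both to the solutions of Lemma \ref{reg} and to solutions in $\cX$ with $\epsilon=0$. All constants are independent of $\epsilon$, because $|Z^\gamma\omega_2^\epsilon|\le C_\gamma\omega_2^\epsilon$.

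\smallskip
\textbf{Step 1. The basic inequality.}
We allow an additional source $\omega_2^\epsilon f_3$ in the second equation, and set
\[
E[s,p]=\frac12\int_\Omega\big(\omega_1As^2+\omega_2^\epsilon Gp\cdot p\big)\dd x .
\]
Multiply the equations by $s$ and $p$, and integrate. The terms $s\dive p+p\cdot\nabla s$ disappear by \eqref{ibp}. Since $\alpha\le\frac12$, we have $d^{-\alpha}\le(\omega_1\omega_3)^{1/2}$, so the term containing $B$ is at most $\delta|s|_{\omega_1}|p|_{\omega_3}$. Integrating the transport terms by parts and using (C2), we obtain
\begin{equation}\label{basic}
\ddt E+c|p|_{\omega_3}^2\le C\delta E+CE^{1/2}\big(|f_1|_{\omega_1}+|f_3|_{\omega_2^\epsilon}\big)+C|f_2|_{\omega_3}^2 .
\end{equation}
This proves uniqueness and the assertion about $t\le t_1$.

\smallskip
\textbf{Step 2. Commutation.}
For $Z=Z_i$ with $i\ge1$, let $L_Zp=Zp-p\cdot\nabla Z+(\dive Z)p$, and let $L_{Z_0}=\partial_t$. Then
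\begin{equation}\label{lie}
\dive L_Zp=(Z+\dive Z)\dive p,\qquad \nabla Zs=\big(Z+(\nabla Z)^\top\big)\nabla s .
\end{equation}
The map $(s,p)\mapsto(Zs,L_Zp)$ preserves $\cX$, because $(Zd)/d$ is smooth.

Let $|\gamma|=k$, and suppose that $Z^\gamma$ contains exactly $j$ time derivatives. Put $s^\gamma=Z^\gamma s$, and let $p^\gamma$ be the corresponding product of operators $L_Z$ applied to $p$. By \eqref{lie}, the pair $(s^\gamma,p^\gamma)$ solves the same system, with sources $f_1^\gamma,f_2^\gamma,f_3^\gamma$ that contain no commutator with $\dive$ or $\nabla$. Here $\omega_2^\epsilon f_3^\gamma$ collects the commutators with $\omega_2^\epsilon GD$.

Let $E_{k,j}$ be the sum of $E[s^\gamma,p^\gamma]$ over all such $\gamma$, and let $E_{k,k+1}=0$. Derivatives of $(s,p)$ of order $k$ occur in the sources only when exactly one factor is commuted with $\omega_1AD_1$ or $\omega_2^\epsilon GD$. There are two possibilities.
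\begin{itemize}
\item The factor is $\partial_t$, or the term contains $v$ or $v_1$. Its coefficient is then $O(\delta)$ by (C2).
\item A spatial factor is commuted with $\omega_1A\partial_t$ or $\omega_2^\epsilon G\partial_t$. The term then has a bounded coefficient and contains $j+1$ time derivatives.
\end{itemize}
The other terms are estimated by Leibniz' rule. For the term containing $B$ we use $|\ell s|_{\omega_3}\le|s|_{\omega_1}$. With $R_k=S_k+\sum_{i<k}\Lambda_{k+1-i}Y_i$, this gives
\begin{equation}\label{comm}
|f_2^\gamma|_{\omega_3}\le C_kR_k,\qquad
|f_1^\gamma|_{\omega_1}+|f_3^\gamma|_{\omega_2^\epsilon}\le C_k\Big(R_k+E_{k,j+1}^{1/2}+\delta\sum_iE_{k,i}^{1/2}\Big).
\end{equation}

\textbf{Step 3. Induction on $k$.}
Let $\cE=\sum_j\vartheta^{k-j}E_{k,j}$, with $0<\vartheta<1$. Then
\[
\vartheta^{k-j}(E_{k,j}E_{k,j+1})^{1/2}\le\vartheta^{1/2}\cE .
\]
For small $\vartheta=\vartheta(k)$, \eqref{basic} and \eqref{comm} therefore give
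\[
\ddt\cE+c_k\sum_{|\gamma|=k}|p^\gamma|_{\omega_3}^2\le\Big(\frac\sigma2+C_k\delta\Big)\cE+C_kR_k^2 .
\]
Multiply by $\exp(-\sigma t-C_k\int_0^t\delta)$ and integrate. Since $\delta\in L^1(I)$, we get
\[
\|e^{-\sigma t/2}Y_k\|_{L^2}\le C_k\|e^{-\sigma t/2}R_k\|_{L^2}.
\]
Interpolation gives $\Lambda_{2+i}\Lambda_{2+j}\le C\Lambda_{2+i+j}$. By \eqref{Sk}, induction on $k$, and interpolation again,
\[
\|e^{-\sigma t/2}Y_k\|_{L^2}\le C_k\sum_{i\le k}\Lambda_{k+2-i}\|q\|_i\le C_k\big(\|q\|_k+\Lambda_{k+2}\|q\|_0\big).
\]

\textbf{Step 4. The normal flux.}
Hardy's inequality states that
\[
\int_0^{z_0/2}z^{-1-\alpha}w^2\dd z\le\frac4{\alpha^2}\int_0^{z_0/2}z^{1-\alpha}(\partial_zw)^2\dd z
\]
whenever the left side is finite. Apply it to $w=Z^\gamma(\jmath p^z)$. We have $\partial_z(\jmath p^z)=\jmath\dive p-\partial_y(\jmath p^y)$, and $\dive p$ is given by the first equation. Since $1/\omega_1\le\omega_3$, we obtain \eqref{flux}.

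\smallskip
\textbf{Step 5. Existence.}
As $\epsilon\to0$, a subsequence of the solutions of Lemma \ref{reg} converges in $C^\infty_{\rm loc}(I\times\Omega)$. The limit solves \eqref{L}. By Steps 3 and 4 and Fatou's lemma, it belongs to $\cX$.
\end{proof}

\subsection{Exponential Decay near the Flood Wave}
In this subsection $I=[0,\infty)$ and $\epsilon=0$. We first consider the system at $U=0$:
\begin{equation}\label{L0}
\omega_1A_0s_t+\dive p=\omega_1f_1,\qquad \omega_2G_0p_t+\omega_3M_0p+\nabla s=\omega_3f_2 .
\end{equation}

\begin{Lemma}\label{frozen}
There is $\sigma>0$, depending only on the reference configuration, with the following property. Let $(s,p)\in\cX$ solve \eqref{L0}, and suppose that $\mu(t):=\int_\Omega\omega_1A_0s\dd x\to0$ as $t\to\infty$. Then, for $\eta\in\{\sigma/2,\sigma\}$ and all $k$,
\[
\|e^{\eta t}Y_k\|_{L^2(I)}\le C_k\|e^{\eta t}S_k\|_{L^2(I)} .
\]
\end{Lemma}

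\begin{proof}
\textbf{Step 1. A Poincar\'e inequality.}
The weight $\omega_1$ is integrable. Let $\langle\phi\rangle$ denote the mean of $\phi$ with respect to it. We claim that
\begin{equation}\label{poincare}
|\phi-\langle\phi\rangle|_{\omega_1}\le C|\nabla\phi|_{1/\omega_3}.
\end{equation}
By the ordinary Poincar\'e inequality on the strip $\{z_0/2<z<z_0\}$, we may subtract a constant and assume that the $L^2$ norm of $\phi$ on this strip is bounded by the right side. We then apply the one-dimensional Hardy inequalities
\[
\int z^{\alpha-1}w^2\le\frac4{\alpha^2}\int z^{\alpha+1}(\partial_zw)^2,\qquad
\int e^{\lambda x_1}w^2\le\frac4{\lambda^2}\int e^{\lambda x_1}(\partial_{x_1}w)^2
\]
to $w=\chi\phi$ and to $w=(1-\chi)\phi$, respectively. This proves \eqref{poincare}.

\smallskip
\textbf{Step 2. A Lyapunov functional.}
Let $\cH$ be the Hilbert space of functions with $\langle\phi\rangle=0$, normed by $|\nabla\phi|_{1/\omega_3}$. By \eqref{poincare}, there is a unique $\varphi(t)\in\cH$ such that $\Theta=\nabla\varphi/\omega_3$ satisfies
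\begin{equation}\label{theta}
\int_\Omega\Theta\cdot\nabla\phi\dd x=\int_\Omega\omega_1A_0s\phi\dd x\qquad\text{for all }\phi\in\cH .
\end{equation}
Differentiating in time, and using the first equation of \eqref{L0} and \eqref{ibp}, we find
\[
|\Theta|_{\omega_3}\le C|s|_{\omega_1},\qquad|\Theta_t|_{\omega_3}\le|p|_{\omega_3}+C|f_1|_{\omega_1}.
\]
The second equation shows that $s-\langle s\rangle\in\cH$. With this test function, \eqref{theta} gives
\[
\int_\Omega\Theta\cdot\nabla s\dd x=\int_\Omega\omega_1A_0s^2\dd x-\langle s\rangle\mu\ge c|s|_{\omega_1}^2-C\mu^2 .
\]
Multiply the second equation by $\Theta$ and use $\omega_2\le\omega_3$. It follows that
\[
\ddt\int_\Omega\omega_2G_0p\cdot\Theta\dd x+c|s|_{\omega_1}^2\le C\big(|p|_{\omega_3}^2+S_0^2+\mu^2\big).
\]
For \eqref{L0}, inequality \eqref{basic} holds with $\delta=0$. Adding to it a small multiple of the last inequality, we obtain a functional $\widetilde E$, comparable to $E$, such that
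\[
\ddt\widetilde E+c_0Y_0^2\le C(S_0^2+\mu^2).
\]
Choose $\sigma$ so that $4\sigma\widetilde E\le c_0Y_0^2$ for all $(s,p)$. Then every solution in $\cX$, whatever the limit of $\mu$, satisfies
\begin{equation}\label{Y0}
\|e^{\eta t}Y_0\|_{L^2}\le C\|e^{\eta t}S_0\|_{L^2}+C\|e^{\eta t}\mu\|_{L^2}.
\end{equation}
Under our hypothesis, $\mu(t)=-\int_t^\infty\!\int_\Omega\omega_1f_1$. Hence $\|e^{\eta t}\mu\|_{L^2}\le C\|e^{\eta t}S_0\|_{L^2}$, which proves the case $k=0$.

\smallskip
\textbf{Step 3. Derivatives.}
Apply \eqref{Y0} to $(s^\gamma,p^\gamma)$, with $|\gamma|=k\ge1$. The source $\omega_2f_3^\gamma$ can be included in $\omega_3f_2^\gamma$, because $\omega_2\le\omega_3$. Let $\mu^\gamma=\int_\Omega\omega_1A_0s^\gamma\dd x$. If $Z^\gamma$ has a spatial factor, integration by parts gives $|\mu^\gamma|\le CY_{k-1}$. Otherwise $|\mu^\gamma|=|\partial_t^k\mu|\le CS_{k-1}$.

Now use \eqref{comm} with $\delta=0$. The lemma follows by induction on $k$ and, for fixed $k$, by descending induction on the number of time derivatives.
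\end{proof}

\begin{Lemma}\label{decaylemma}
For the solution in Lemma \ref{energy}, the norms $\|e^{\sigma t}Y_k\|_{L^2(I)}$ are tamely bounded.
\end{Lemma}

\begin{proof}
The solution satisfies \eqref{L0} with the sources
\begin{align*}
\tilde f_1&=f_1-(A-A_0)s_t-Av_1\cdot\nabla s-Qs,\\
\tilde f_2&=f_2-d^{1-\alpha}\big((G-G_0)p_t+Gv\cdot\nabla p\big)-(M-M_0)p-\ell Bs .
\end{align*}
By (C3), the corresponding norms satisfy
\begin{equation}\label{tildeS}
\widetilde S_k\le S_k+C_ke^{-\sigma t}\sum_{i\le k+1}\Lambda_{k+1-i}Y_i .
\end{equation}
By Lemma \ref{energy}, $\|e^{\sigma t/2}\widetilde S_k\|_{L^2}$ is tamely bounded. In particular, $\mu'\in L^1(I)$, so $\mu$ has a limit.

The first equation of \eqref{L} is in conservation form, by the definition of $Q$. Therefore \eqref{masszero} gives
\[
\int_\Omega\omega_1As\dd x=\int_0^t\!\!\int_\Omega\bar hq_1\longrightarrow0 .
\]
The left side differs from $\mu$ by $O(e^{-\sigma t}Y_0)$, which is in $L^2(I)$. Hence the limit of $\mu$ is zero.

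Lemma \ref{frozen} with $\eta=\sigma/2$ now bounds $\|e^{\sigma t/2}Y_k\|_{L^2}$ tamely. By \eqref{tildeS}, $\|e^{\sigma t}\widetilde S_k\|_{L^2}$ is then tamely bounded. A second application of Lemma \ref{frozen}, with $\eta=\sigma$, finishes the proof.
\end{proof}

\subsection{Regularity at the Front}

\begin{proof}[Proof of Proposition \ref{linear}]
Injectivity and the last assertion follow from Lemma \ref{energy}, since $\dot U\in\cU_0$ implies $(s,p)\in\cX$. Given $q\in\cG_0$, let $(s,p)$ be the solution of \eqref{L}, and define $\dot U$ by \eqref{good}. It is flat and solves $P'(U)\dot U=q$ in $I\times\Omega$.

It remains to show that $\dot U\in\cU$. Every inclusion below comes with a tame bound, because we use the operations of Lemma \ref{calculus} only a fixed number of times.

\smallskip
\textbf{Step 1. Initial weights.}
The norms $\|e^{\sigma t}Y_k\|_{L^2(I)}$ are tamely bounded, by Lemma \ref{energy} if $I$ is bounded and by Lemma \ref{decaylemma} otherwise. Together with \eqref{flux}, this gives
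\[
\dot\psi\in\cA^{-\alpha/2},\qquad p\in\cA^{(\alpha-1)/2},\qquad p^z\in\cA^{\alpha/2}.
\]
This suffices away from $\partial\Omega$, so we work in $\{z<z_0/2\}$. There $\chi=\ell=1$, $h=\bar h$ and $F'(u)\ge c$.

Let $\theta_0=(1+\alpha)/2<1$. Since $3\alpha/2\le\theta_0$, the second equation of \eqref{L} gives $\nabla\dot\psi\in\cA^{-\theta_0}$. By Lemma \ref{calculus}(ii), $\dot\psi\in\cA$, and hence $\xi\in\cA$. As $\nabla v\in\cA^{-\alpha}$ and $\nabla v^z\in\cA$, formula \eqref{good} gives
\begin{equation}\label{start}
\dot v\in\cA^{-\theta_0},\qquad \bar h\dot v^z\in\cA^{\alpha/2}.
\end{equation}

\textbf{Step 2. Improvement of the weights.}
Suppose that $\nabla\dot\psi,\dot v\in\cA^{-\theta}$, with $0\le\theta<1$. Then $\dot J\in\cA^{-\theta}$. Direct linearization of $P_1$ gives
\[
\partial_t(\dot J\bar h)+\dive(\dot J\bar hv+J\bar h\dot v)=\bar hq_1,
\]
so $\partial_z(\jmath J\bar h\dot v^z)\in\cA^{\alpha-\theta}$. The flux $\jmath J\bar h\dot v^z$ vanishes at $z=0$, by \eqref{start}. Integrating from $z=0$, we obtain
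\begin{equation}\label{vz}
\dot v^z\in\cA^{1-\theta}.
\end{equation}

Direct linearization of $P_2$, with $\dot\Phi=\dot\psi\nu$ and $\dot u=D\dot\Phi+K\dot v$, gives
\begin{equation}\label{mom}
\begin{aligned}
g\kappa\nabla\dot\psi+K^\top F'(u)K\dot v
={}&K^\top q_2+g\alpha\dot\psi(\nabla\nu)^\top\nabla_Xh^{1+\beta}-K^\top F'(u)D\dot\Phi\\
&-\bar h^\beta K^\top\big(D\dot u+\dot v\cdot\nabla u+\nabla_X^2b\,\dot\Phi\big).
\end{aligned}
\end{equation}
By \eqref{vz}, $\dot v\cdot\nabla u\in\cA^{-\theta}$. The second line is therefore in $\cA^{1-\alpha-\theta}$. The other terms on the right, and $\partial_y\dot\psi$, are in $\cA$.

Put $\theta'=\max\{0,\theta-1+\alpha\}$, and take the scalar product of \eqref{mom} with $\partial_y$. The coefficient of $\dot v^y$ is $K\partial_y\cdot F'(u)K\partial_y\ge c$, so $\dot v^y\in\cA^{-\theta'}$. The scalar product with $\partial_z$ then gives $\partial_z\dot\psi\in\cA^{-\theta'}$. Thus $\theta$ may be replaced by $\theta'$. Since $1-\alpha\ge\frac12$, two such steps lead from $\theta_0$ to $0$.

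\smallskip
\textbf{Step 3. Conclusion.}
With $\theta=0$ we have $\dot v^z\in\cA^1$ and $\nabla\dot\psi\in\cA$. Hence $\dot\psi$, $\partial_y\dot\psi$ and $D\dot\Phi$ belong to $\cB$. The second line of \eqref{mom} is in $\cA^{1-\alpha}\subset\cB$, so the whole right side is in $\cB$. The same two scalar products give $\dot v^y\in\cB$, and then $\partial_z\dot\psi\in\cB$. Therefore $\dot U\in\cU_0$, and \eqref{tame} holds.
\end{proof}

\section{Existence and Uniqueness for the Nonlinear Problem}\label{sec4}

\subsection{The Local Inverse and the Approximate Solution}
Near $(U_*,0)$, consider the smooth tame map
\[
\cU\times\cU_0\to\cU\times\cG_0,\qquad (U,W)\mapsto\big(U,\ P(U+W)-P(U)\big).
\]
Its derivative is triangular, with diagonal entries the identity and $P'(U+W)$. By Proposition \ref{linear}, it has a tame inverse. The inverse is continuous, by \eqref{tame} and the identity
\[
P'(U)^{-1}-P'(\widetilde U)^{-1}=P'(U)^{-1}\big(P'(\widetilde U)-P'(U)\big)P'(\widetilde U)^{-1}.
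\]
Lemma \ref{NM} therefore gives a smooth map $\cS$, from a convex neighborhood of $(U_*,0)$ in $\cU\times\cG_0$ into $\cU_0$, such that $W=\cS(U,q)$ is the only solution near $0$ of
\begin{equation}\label{inverse}
P(U+W)=P(U)+q .
\end{equation}
Differentiating along a segment, we get
\begin{equation}\label{segment}
\cS(U,q)=\int_0^1P'\big(U+\cS(U,\vartheta q)\big)^{-1}q\dd\vartheta .
\end{equation}
In particular, $\cS(U,q)$ vanishes for $t\le t_1$ if $q$ does.

For compatible data and smooth $F$, all the $U_j$ belong to $\cU$. Following Borel, put
\begin{equation}\label{borel}
U^a=\sum_{j\ge0}\zeta(t/T_j)\frac{t^j}{j!}U_j .
\end{equation}
If $T_j\le1$ decreases fast enough, the series converges in $\cU$. By the definition of the $U_j$, the residual $P(U^a)$ is flat.

\subsection{Proof of Theorem \ref{local}}\label{pflocal}
In Steps 1 and 2, $F$ is smooth on the range of $u$.

\smallskip
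\textbf{Step 1. Existence.}
By Lemma \ref{A2}, $U^a$ is admissible at $t=0$, and hence on some interval $I=[0,T]$. Take $U_*=U^a$. Since $P(U^a)$ is flat,
\[
q=-\zeta(t/t_1)P(U^a)\longrightarrow0\quad\text{in }\cG_0\qquad\text{as }t_1\to0 .
\]
For small $t_1$, the state $U=U^a+\cS(U^a,q)$ is admissible and has the given data. By \eqref{inverse}, $P(U)=0$ on $[0,t_1]$. The trace of $\psi$ on $\partial\Omega$ is smooth, by Lemma \ref{calculus}(ii), and the trace of the equation $P_2=0$ is \eqref{tip}.

\smallskip
\textbf{Step 2. Uniqueness in $\cU$.}
Let $U$ and $\widetilde U$ be admissible solutions in $\cU$ with the same data. They have the same derivatives $U_j$, so $\widetilde U-U$ is flat. Hence $W=\zeta(t/t_1)(\widetilde U-U)$ tends to $0$ in $\cU_0$ as $t_1\to0$.

Take $U_*=U$. For small $t_1$ we have $W=\cS(U,q)$, where $q=P(U+W)$ vanishes for $t\le t_1$. By \eqref{segment}, $\widetilde U=U$ for $t\le t_1$. The argument can be restarted at any time up to which the two solutions agree, so they coincide. This proves the theorem in configuration (W).

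\smallskip
\textbf{Step 3. The unmodified friction law in (B).}
Recall that $\Phi$ is the identity for $z\ge z_0$. Where $h>0$, the system is symmetrizable hyperbolic with a locally Lipschitz source. Its $C^1$ solutions are therefore locally unique and have finite speed of propagation.

For existence, let $\Sigma$ be the solution of Step 1 for the modified $F$. Extend the restriction of the data to $\{z\ge z_0\}$ smoothly to a large torus, with positive depth. Let $\Sigma'$ be the solution for the unmodified $F$ given by Lemma \ref{interior}. In a thin strip just beyond $\{z=2z_0\}$ we have $|u_0|>c/2$, so $\Sigma$ and $\Sigma'$ agree there for a short time. Using $\Sigma$ between this strip and the front, and $\Sigma'$ elsewhere, we obtain a regular solution.

For uniqueness, suppose that two regular solutions agree up to time $t_0$. By finite speed of propagation, they agree in $\{z\ge z_0\}$ for a short time after $t_0$. Extend their common value at $t_0$ smoothly from $\Omega_*$ to $\Omega$, with positive depth. Let $\Sigma$ be the corresponding solution for a modified $F$.

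For a short time, each of the two solutions agrees with $\Sigma$ in $\{z_0\le z\le\frac32z_0\}$. Replacing its inner part by $\Sigma$ gives a solution in $\cU$ of the modified problem, which equals $\Sigma$ by Step 2. Hence the two solutions also agree near the front. \qed

\subsection{Proof of Theorem \ref{global}}
Take $I=[0,\infty)$, $U_*=0$, and $\sigma$ as in Lemma \ref{frozen}. We may assume $\eps>0$. In \eqref{borel}, choose $T_j=1$ for $j\le N$, and the other $T_j$ so small that $\|U^a\|_N\le C\eps$.

Let $q=-P(U^a)$. It is flat, and $\|q\|_{N-k_0}\le C\eps$ because $P(0)=0$. Since $U^a=0$ for $t\ge2$, the mass condition in \eqref{small} gives
\[
\int_0^\infty\!\!\int_\Omega\bar hq_1\dd x\dd t=\int_\Omega(Jh-H)\big|_{t=0}\dd x=\int_{\RR\times\TT}(h_0-H)\dd X=0 .
\]
Thus $q\in\cG_0$.

The map $\cS$ is continuous and $\cS(0,0)=0$. Moreover, every neighborhood of zero contains a ball for one of the norms $\|\cdot\|_k$. Hence, for $N$ large and $\eps_0$ small, $\cS(U^a,\vartheta q)$ is defined for $0\le\vartheta\le1$, and
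\[
\|U^a+\cS(U^a,\vartheta q)\|_{3+k_0}\le1 .
\]
The state $U=U^a+\cS(U^a,q)\in\cU$ solves $P(U)=0$ on $[0,\infty)$. By \eqref{segment} and \eqref{tame}, $\|U\|_3\le C\eps$. Since $u-e_1=\psi_t\nu+Kv$, Lemma \ref{calculus}(i) gives \eqref{decay}, as well as the exponential decay of every $Z^\gamma\psi$. Uniqueness was proved in Step 2 of \S\ref{pflocal}. \qed

\appendix
\section{Some Auxiliary Lemmas}\label{appA}

We use the terminology of \cite[Part II]{Hamilton}. The first lemma combines Theorems II.3.1.1 and III.1.1.1 of that paper.

\begin{Lemma}[Nash--Moser]\label{NM}
Let $\mathcal P$ be a smooth tame map from an open subset $\mathcal O$ of a tame Fr\'echet space into a tame Fr\'echet space. Suppose that $\mathcal P'(f)$ is bijective for every $f\in\mathcal O$, and that $(f,q)\mapsto\mathcal P'(f)^{-1}q$ is continuous and tame. Then $\mathcal P$ is locally invertible, and its local inverses are smooth tame maps.
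\end{Lemma}

\begin{Lemma}\label{calculus}
The spaces of \S\ref{notation} have the following properties.
\begin{enumerate}
\item[\rm(i)] We have $e^{\sigma t-\lambda x_1/2}|Z^\gamma f|\le C\|f\|_{|\gamma|+2}$, and the norms satisfy the usual interpolation inequalities. Products, and compositions with smooth functions, satisfy tame estimates in $\cA$ and in $\cB$. The fields $Z_i$ preserve $\cA^\theta$ and $\cB$. Moreover, $\cA_\infty\cA^\theta\subset\cA^\theta$, $\cB_\infty\cB\subset\cB$ and $\cA^{1-\alpha}\subset\cB$.
\item[\rm(ii)] Let $\theta>-1$. Near $\partial\Omega$, the operator $f\mapsto\int_0^zf$ maps $\cA^\theta$ into $\cA^{\theta+1}$ without loss of derivatives. If $f$ lies in some $\cA^{\theta'}$ and $\nabla f\in\cA^\theta$, then $f$ has a trace $f_0$ with $e^{\sigma t}f_0\in H^\infty(I\times\partial\Omega)$, and $f-\chi f_0\in\cA^{\theta+1}$.
\item[\rm(iii)] $\cU$, $\cG$, $\cU_0$ and $\cG_0$ are tame Fr\'echet spaces.
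\end{enumerate}
\end{Lemma}

\begin{proof}
(i) After the dilation $z=2^{-j}\tilde z$, the norm on each shell near $\partial\Omega$ is an ordinary $H^k$ norm of $e^{\sigma t-\lambda x_1/2}f$ on a fixed three-dimensional domain. The same is true away from $\partial\Omega$, without dilation. The weight is at least $1$, so the statements for $\cA$ are the Sobolev, interpolation and Moser inequalities. Those for $\cB$ follow from the chain rule.

(ii) Write $\int_0^zf=z\int_0^1f(t,\vartheta z,y)\dd\vartheta$. Dilation by $\vartheta$ has norm at most $C\vartheta^\theta$ on $\cA^\theta$, and this is integrable. The statement about traces follows by applying the result to $\partial_zf$.

(iii) Use a dyadic partition of unity, the dilations above, and a Seeley extension in $t$. They make $\cA$ a tame direct summand of a space of bounded sequences of $H^\infty$ functions on products of lines and circles. Such a space is tame, by the Littlewood--Paley decomposition.

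By (ii), $\cB\simeq H^\infty\oplus\cA^{1-\alpha}$, and the space of the functions $\psi$ is isomorphic to $H^\infty\oplus H^\infty\oplus\cA^{2-\alpha}$. For $v$, use the components $\chi v^z$, $\chi v^y$ and $(1-\chi)v$. Flat functions form a tame direct summand: extend them by zero to $t<0$, and project by subtracting the Seeley extension from $t\le0$. Finally, \eqref{masszero} defines a closed subspace of codimension one.
\end{proof}

\begin{Lemma}\label{interior}
Let $h_0>0$, $u_0$ and $b$ be smooth on a flat two-dimensional torus, and let $F(u)=|u|u$. Then the first two equations of \eqref{SV} have a $C^1$ solution with these data for a short time.
\end{Lemma}

\begin{proof}
We use the usual iteration for symmetric hyperbolic systems \cite{Kato}, with the source evaluated at the previous iterate. For a short time it is bounded in $H^{17/8}\subset C^1$ and contractive in $L^2$, provided that $F$ maps bounded sets of $H^{17/8}$ to bounded sets. We check this property. Almost everywhere,
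\[
\nabla^2F(u)=F'(u)\nabla^2u+F''(u)(\nabla u,\nabla u),
\]
where the last term is taken to be zero if $u=0$. The first term is in $H^{1/8}$, because $F'(u)$ is Lipschitz.

For the second term, note that $\nabla u\otimes\nabla u\in H^1$, and that $F''$ is homogeneous of degree zero. Hence
\[
|F''(u(x+w))-F''(u(x))|\le C\min\{1,|w|/|u(x)|\}\le C|w|^{1/4}|u(x)|^{-1/4}.
\]
For each component $u_i$, we replace $|u_i|^{-1/2}$ by $(u_i^2+\vartheta)^{-1/4}$, integrate by parts, and let $\vartheta\to0$. This gives
\[
\int_{\{u_i\ne0\}}|\nabla u_i|^4|u_i|^{-1/2}\le C\int|u_i|^{1/2}|\nabla u_i|^2|\nabla^2u_i|\le C .
\]
The second term is therefore bounded in $B^{1/4}_{2,\infty}\subset H^{1/8}$.
\end{proof}

\section{Remarks on the Initial Data}\label{appB}

\begin{Lemma}\label{A2}
Compatible data satisfy {\rm(A2)} if $\beta>1$. If $\beta=1$, they satisfy {\rm(A2)} if and only if \eqref{chezy} holds.
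\end{Lemma}

\begin{proof}
We compute with the state \eqref{borel}, near $\partial\Omega$ and at $t=0$. The trace of $P_2$ is flat. Hence, up to a flat error, $u=Vn$ on the front, with $V>0$. There $F'(u)=V(\mathrm{Id}+n\otimes n)$. If $\beta>1$, then $h^\beta\nabla_Xu=O(d^{1-2\alpha})\to0$, and (A2) follows.

Let $\tau=\partial_y\Phi/|\partial_y\Phi|$, which has a bounded gradient. Since $\tau\cdot\nabla_Xh^{1+\beta}\in d\cA_\infty$, the equation $\tau\cdot P_2=0$ gives
\[
u\cdot\tau=-h^\beta\,\frac{\tau\cdot(Du+\nabla_Xb)}{|u|}\qquad\text{modulo }d\cA_\infty,
\]
and the fraction lies in $\cB_\infty$. Particles on the front move with velocity $Vn$, so $Dn=-(\partial_\tau V)\tau$ there. Therefore $\tau\cdot(Du+\nabla_Xb)=\partial_\tau(b-\frac12V^2)$ on the front.

Now let $\beta=1$. From $u=D\Phi$ we get $\partial_zu=(\partial_zv^y)\partial_y\Phi+O(1)$. Thus the only unbounded entry of $\nabla_Xu$ is the normal derivative of $u\cdot\tau$. By \eqref{tip}, $gh\,n\cdot\nabla_Xh\to-V^2$ at the front. The quadratic form in (A2) consequently tends to
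\[
V\Big(2w_n^2+w_\tau^2+\frac1g\,\partial_\tau\big(b-\tfrac12V^2\big)w_nw_\tau\Big),
\]
where $w_n=w\cdot n$ and $w_\tau=w\cdot\tau$. This form is positive definite exactly when \eqref{chezy} holds.
\end{proof}

\begin{Lemma}\label{data}
Let $\Omega$ be a bounded smooth domain. Let $\Gamma(t,y)$ be a smooth function on $\RR\times\partial\Omega$, with $\Gamma(0,\cdot)=0$ and $V:=\Gamma_t(0,\cdot)>0$. Then there are compatible data with $\Omega(0)=\Omega$ for which $u_0=Vn$ and $\partial_t^j\psi=\partial_t^j\Gamma$ on $\{t=0\}\times\partial\Omega$, for all $j$. They remain compatible under every smooth, compactly supported change in $\Omega$ that preserves {\rm(A1)}.
\end{Lemma}

\begin{proof}
Choose $\bar h$ with $g\alpha\bar h^{1+\beta}=V^2z$ near $\partial\Omega$. We work for small $t$ and $z$. Given $\psi$ and $v^y$, we always define $v^z$ by
\[
\jmath J\bar hv^z=-\int_0^z\big(\jmath\bar hJ_t+\partial_y(\jmath J\bar hv^y)\big)\dd z' .
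\]
Then $v^z\in\cA^1$ and $P_1=0$.

\smallskip
\textbf{Step 1. The leading term.}
Start with $\psi=\Gamma+z\psi_1(t,y)$ and $v^y=v^y(t,y)$. Choose $v^y$ so that $u$ is normal to the front. Then choose $\psi_1$ so that $g\alpha|\nabla_Xh^{1+\beta}|=|u|^2$ there; this does not change the trace of $u$. Both functions are smooth and vanish at $t=0$. The trace of $P_2$ is now zero, so $P_2\in\cA^{1-\alpha}$.

\smallskip
\textbf{Step 2. Corrections.}
Suppose that $P_2\in\cA^\theta$, with $\theta\ge1-\alpha$. Adding $\dot\psi\in\cA^{1+\theta}$ and $\dot v^y\in\cA^\theta$ changes $v^z$ by an element of $\cA^{1+\theta}$. By \eqref{mom}, it changes $K^\top P_2$ by
\[
g\kappa(\partial_z\dot\psi)\nabla z+\dot v^yK^\top F'(u)K\partial_y\qquad\text{modulo }\cA^{\theta+1-\alpha}.
\]
The nonlinear terms are included in the remainder, since they lie in $\cA^{2\theta}$. The two vectors in this formula are linearly independent, because $F'(u)>0$. We can therefore choose the correction so that $P_2\in\cA^{\theta+1-\alpha}$.

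Repeat this indefinitely. Multiply each correction by a cut-off $\chi(z/\vartheta_i)$, which does not affect its behavior at $z=0$. If $\vartheta_i\to0$ fast enough, the sum converges asymptotically and $\psi|_{t=0}$ is small in $C^1$. The resulting state satisfies $P(U)\in\cA^\theta$ for every $\theta$.

\smallskip
\textbf{Step 3. The data.}
Take the values of $(\psi,u)$ at $t=0$, and extend them smoothly to $\Omega$ so that (A1) holds. The equations express $\partial_t(\psi,u)$ as a smooth function of $(x,\psi,u,\nabla\psi,\nabla u)$. Along our state, each derivative of this function grows at most like a power of $1/z$.

By induction on $j$, the derivatives $U_j$ of the data differ from those of our state by functions that vanish to infinite order at $z=0$. Hence the data are compatible. The last assertion holds because the $U_j$ depend locally on the data.
\end{proof}

\end{document}
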